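\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\Stress}{\mathrm{Stress}}
\newcommand{\Energy}{\mathrm{Energy}}

\title{Non-Expansive Dimensionality Reduction in $\ell_1$ for Average Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Johnson-Lindenstrauss lemma fails in $\ell_1$: some $n$-point sets need dimension $n^{\Omega(1/D^2)}$ for worst case distortion $D$. It has been an open question whether polynomial dimension is also needed for average distortion, in the sense of Rabinovich and Naor, where no distance may grow and only the average distance has to be retained. For constant average distortion the known bounds on the dimension ranged from logarithmic to linear in $n$.

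We prove that $\ell_1$ does admit average dimensionality reduction. For every fixed $\eps>0$, every $n$-point subset of $L_1$ has a non-expansive map into $\ell_1^k$, with $k=n^{o(1)}$, whose average distortion is at most $1+\eps$. The same holds for all moments of the distances, and for the practical measures \emph{stress} and \emph{energy}.

We also prove that the dimension cannot be polylogarithmic. Average distortion $D$ requires $k\ge\exp\big(\Omega(\sqrt{\log n}/(D\log\log n))\big)$. Consequently the optimal average distortion in polylogarithmic dimension is $(\log n)^{1/2-o(1)}$, which is essentially what a single coordinate achieves.
\end{abstract}

\section{Introduction}

Metric dimensionality reduction asks how few coordinates are needed to represent a finite set of vectors while roughly keeping its distances. For Euclidean data the question is now well understood. The Johnson-Lindenstrauss (JL) lemma \cite{JL} gives distortion $1+\eps$ in dimension $O(\log n/\eps^2)$, and the optimal dimension is known up to a constant factor in all ranges of the parameters \cite{LN17,AK17,Jain26}. The same is true for the average measures of quality that are common in applications: upper bounds were given in \cite{BFN19}, and Bartal, Fandina and Larsen \cite{BFL21} completed the matching lower bounds.

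For data in $\ell_1$ there is no such lemma. Brinkman and Charikar \cite{BC05} (see also \cite{LN04}) found $n$-point subsets of $\ell_1$ that need dimension $n^{\Omega(1/D^2)}$ for distortion $D$. For distortion $1+\eps$ the lower bound is $n^{1-O(1/\log(1/\eps))}$ \cite{ACNN11}, while $O(n/\eps^2)$ dimensions suffice \cite{NR13}. A recent preprint \cite{OAI26} obtains dimension $n^{o(1)}$ in $\ell_p$ for every $1<p<\infty$, so $p=1$ is exceptional among the finite exponents. The hard examples for $\ell_1$ exploit pairs at very many scales, and most of these pairs contribute little to an average. It is therefore natural to ask whether the obstruction survives when quality is measured on average.

\paragraph*{Practical distortion measures}
Let $f$ be a map from a finite metric space $(X,d)$ to a normed space. Write $d_{xy}=d(x,y)$ and $\hat d_{xy}=\norm{f(x)-f(y)}$. The map is \emph{non-expansive} if $\hat d_{xy}\le d_{xy}$ for all pairs. We do not require it to be injective. The following notion was introduced by Rabinovich \cite{Rab08} for $q=1$ and developed by Naor \cite{Naor18,Naor21}.

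\begin{definition}[Average distortion]
For $q\ge1$, the $q$-average distortion of a non-expansive map $f$ is
\[
\Big(\sum_{x,y\in X}d_{xy}^q\Big/\sum_{x,y\in X}\hat d_{xy}^q\Big)^{1/q}.
\]
\end{definition}

We also consider two of the measures studied in \cite{BFN19,BFL21}.

\begin{definition}[Additive measures]
For $q\ge 1$ and $|X|=n$,
\[
\Stress_q(f)=\bigg(\frac{\sum_{x,y}|\hat d_{xy}-d_{xy}|^q}{\sum_{x,y}d_{xy}^q}\bigg)^{1/q},\qquad
\Energy_q(f)=\bigg(\frac1{n(n-1)}\sum_{x\ne y}\Big|\frac{\hat d_{xy}}{d_{xy}}-1\Big|^q\bigg)^{1/q}.
\]
\end{definition}

Non-expansion is a worst case guarantee that near points stay near. This guarantee is what makes average distortion useful for sparsest cut and near neighbor search \cite{Rab08,KNT21}, and it is also the source of the difficulty. In Naor's terminology \cite{Naor18}, a normed space \emph{admits average dimension reduction} with distortion $D$ if each of its $n$-point subsets has a non-expansive map, with $2$-average distortion at most $D$, into a subspace of dimension $n^{o(1)}$. Euclidean space has this property by the JL lemma, and $\ell_\infty$ fails it for every $D$ because of expanders \cite{Naor18,Naor21}. The following question is stated as open in the survey \cite{Esk22}:
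\begin{center}
\emph{Does $\ell_1$ admit average dimension reduction with some distortion $D$?}
\end{center}
To our knowledge, for constant $D$ the best upper bound on the dimension was the linear one inherited from the worst case, and the best lower bound was the logarithmic one given by the Hamming cube.

\paragraph*{Our results}
We answer the question positively, for every $D>1$. Throughout, $\log$ is to base $2$, $C$ and $c$ denote positive absolute constants, $n$ exceeds an absolute constant, and
\[
\eta=\eta(n)=\frac{\log\log\log n}{\log\log n}.
\]

\begin{theorem}\label{thm:average}
For every $0<\eps<1$ and every $n$-point subset $X$ of $L_1$ there is a non-expansive map $f:X\to\ell_1^k$ with $k\le n^{C\eta/\eps}$ such that, simultaneously for all $q\ge1$, the $q$-average distortion of $f$ is at most $1+\eps$ and $\Stress_q(f)\le\eps$.
\end{theorem}

Almost all individual distances can be preserved as well, however widely their scales vary.

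\begin{theorem}\label{thm:partial}
For every $0<\eps,\gamma<1$ and every $n$-point subset $X$ of $L_1$ there is a non-expansive map $f:X\to\ell_1^k$ with $k\le e^{C/(\eps\gamma^2)}n^{C\eta/\eps}$ such that $\hat d_{xy}\ge(1-\eps)d_{xy}$ for all but a $\gamma$ fraction of the pairs. In particular $\Energy_q(f)\le\eps+\gamma^{1/q}$ for all $q\ge1$.
\end{theorem}

Both theorems follow from a statement about individual pairs.

\begin{theorem}\label{thm:terminal}
Let $X$ be an $n$-point subset of $L_1$, let $T\subseteq X$ have $t\ge1$ points, and let $0<\eps<1$. There is a map $f:X\to\ell_1^k$ with $k\le e^{Ct^2/\eps}n^{C\eta/\eps}$ such that for all $x,y\in X$,
\[
d_{xy}-\eps\max\{d_{xy},\,d(x,T)\}\ \le\ \hat d_{xy}\ \le\ d_{xy}.
\]
\end{theorem}

One might hope that the dimension could be logarithmic, as in the JL lemma. This is false.

\begin{theorem}\label{thm:lower}
For all $n$ and $k\ge2$ there is an $n$-point subset of $\ell_1$ such that every non-expansive map of it into $\ell_1^k$ has $q$-average distortion at least
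\[
\frac{c\sqrt{\log n}}{\log k\cdot\log\log n}\qquad\text{for every }1\le q\le2.
\]
\end{theorem}

The same bound holds for maps into $k$-dimensional subspaces of $L_1$, since these embed into $\ell_1^{O(k\log k)}$ with distortion $2$ \cite{Tal90}. By \cite{ARV09}, every $n$-point subset of $L_1$ has a non-expansive map into the line with $1$-average distortion $O(\sqrt{\log n})$. So the optimal $1$-average distortion is $(\log n)^{1/2-o(1)}$ whenever $\log k=(\log n)^{o(1)}$, and it drops to $1+o(1)$ for some $k=n^{o(1)}$. Our bounds do not determine the dimension needed for constant distortion. They place it between $\exp((\log n)^{1/2-o(1)})$ and $n^{o(1)}$.

\paragraph*{Techniques}
Represent the points as $\{0,1\}$-valued functions on a probability space of cuts. Sampling $k$ cuts preserves the large distances. It is far from non-expansive, since a pair at distance much less than $1/k$ may be separated by a sampled cut. We therefore first perturb the functions slightly, so that differences of close points become bounded in $L_\infty$ and hardly grow in $L_1$. After this step sampling works for all pairs.

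Conditional expectation with respect to $N$ of the functions has the desired effect near these $N$ points. It is a contraction that fixes them, and it has only $2^N$ atoms. We can afford $N=\sqrt{\log n}$, so we must use different conditional expectations in different regions and pay for the pairs that cross between regions. Every point has many scales at which its neighborhood grows by a factor of at most $N$, and at such a scale the payment is small. However, these scales depend on the point, and a point may lie near a boundary at a great number of scales. We avoid paying at all of them by trying only a few random scales first, then more, and only as a last resort all of them.

For the lower bound we start from the fact that a \emph{linear} contraction into $\ell_1^k$ shrinks a typical vector in the span of $N$ random signs by a factor of about $\sqrt{N/\log k}$. The usual way to extract a linear map from a Lipschitz map is to average over a grid in the ambient space. Here such a grid would have more than $2^k$ points. We instead arrange the coordinates in a binary tree and average along one branch at a time, with a finer grid at each depth. This takes only about $\exp(N\log k)$ points, up to logarithmic factors in the exponent.

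\paragraph*{Related work}
If small distances are allowed to expand, a bounded range of distances in $\ell_1$ can be preserved in logarithmic dimension \cite{KOR00,BG16}. Theorem~\ref{thm:lower} shows that non-expansion changes the problem substantially. Embeddings that may fail on a small fraction of the pairs were introduced in \cite{KSW09}. The average of the pairwise distortions, which is a different measure from the one above, is studied in \cite{ABN11} for general metrics and in \cite{LMN05} for subsets of $L_1$.

Our upper bound uses several known ideas. The conditional expectations are the classical proof of the uniform approximation property of $L_1$ \cite{PR75}. The random partition at a single scale is that of \cite{CKR04}. Gluing maps along random partitions is due to Lee and Naor \cite{LN05}, charging scales to the growth of balls appears in \cite{KLMN05}, and reusing coordinates for distant scales goes back to \cite{Ass83}. For the lower bound, the linear obstruction is related to those in \cite{FJS88,CS02}, linearization by averaging comes from \cite{Lin64,Bou87}, and our last step adapts the Maurey-Pisier argument \cite{Pis86} to the cube. The proofs below rely only on standard facts: the cut representation of $L_1$ metrics and the inequalities of Bernstein and Khintchine.

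\section{Upper bound for average distortion and additive measures}\label{sec:upper}

In this section we prove the following statement about sets of bounded diameter. Appendix~\ref{app:diameter} deduces Theorem~\ref{thm:terminal} from it, and Appendix~\ref{app:measures} deduces Theorems~\ref{thm:average} and~\ref{thm:partial}.

\begin{proposition}\label{prop:bounded}
Let $X\subset L_1$ have at most $n$ points and diameter at most $1$, and let $0<\eps,\delta<1$. There is a non-expansive map $f:X\to\ell_1^k$ with $k\le\delta^{-1}n^{C\eta/\eps}$ such that $\hat d_{xy}\ge(1-\eps)d_{xy}-\delta$ for all $x,y\in X$.
\end{proposition}

We write $B(x,r)$ for the closed ball in $X$, and we fix $N=\lceil\sqrt{\log n}\,\rceil$.

\subsection{Partitioning the points}

Our first goal is to give every point $x$ a random set $A_x$ of at most $N$ points that comes close to $x$. Nearby points should usually get the same set. This part works in any metric space. We begin with a single scale.

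\begin{lemma}\label{lem:level}
Let $(X,d)$ be a finite metric space, let $L\ge1$ and $r>0$, and put $R=\Theta r$, where $\Theta=Le^L(1+\ln 2N)$. Call $x$ \emph{good} if $|B(x,7R)|\le N|B(x,r/2)|$. There are a random number $s\in[r,R]$, a random set $U\subseteq X$ containing all good points, and random sets $A_x\subseteq X$ for $x\in U$, such that $|A_x|\le N$, $d(x,A_x)\le s$, and for all $x,y\in X$,
\[
\E\big[s\cdot\one\{x,y\text{ are split}\}\big]\le\frac{2d(x,y)}{L}.
\]
Here $x,y$ are \emph{split} if exactly one of them is in $U$, or if both are in $U$ and $A_x\ne A_y$.
\end{lemma}

\begin{proof}
If there are no good points, take $U=\emptyset$ and $s=r$. Otherwise let $Z$ be a maximal set of good points with pairwise distances greater than $r$. We claim that
\begin{equation}\label{eq:packing}
|Z\cap B(v,3R)|\le N\qquad\text{for every }v\in X.
\end{equation}
For $z\in Z\cap B(v,3R)$ we have $B(z,r/2)\subseteq B(v,4R)\subseteq B(z,7R)$. Since $z$ is good, $B(z,r/2)$ contains at least a $1/N$ fraction of $B(v,4R)$. The balls $B(z,r/2)$ are disjoint, and \eqref{eq:packing} follows.

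Choose $s\in[r,re^L]$ with density $1/(Ls)$, and let $U=\{x:d(x,Z)\le s\}$. By the maximality of $Z$, this set contains all good points. Independently, choose $\rho$ uniformly in $[R,2R]$ and choose a uniformly random order on $Z$. The \emph{center} of $x\in U$ is the first $z\in Z$ with $d(x,z)\le\rho$, which exists because $s\le R$. If $z$ is the center of $x$, put $A_x=Z\cap B(z,3R)$. Then $|A_x|\le N$ by \eqref{eq:packing}. The point of $Z$ nearest to $x$ is within $s+2R\le3R$ of $z$, so $d(x,A_x)\le s$.

Fix $x,y$. Exactly one of them is in $U$ only if $s$ lies between $d(x,Z)$ and $d(y,Z)$. As $s$ has density $1/(Ls)$, this event contributes at most $d(x,y)/L$ to the expectation.

It remains to consider the event that $x,y\in U$ have different centers. By \eqref{eq:packing}, at most $2N$ points of $Z$ are within $2R$ of $\{x,y\}$. List them as $z_1,z_2,\dots$ by increasing distance from $\{x,y\}$. Let $z_i$ be the first point in the random order for which $B(z_i,\rho)$ meets $\{x,y\}$. If the centers differ, then $\rho$ lies between $d(x,z_i)$ and $d(y,z_i)$, and $z_i$ precedes all of $z_1,\dots,z_{i-1}$ in the random order. For a given $i$ these two events have joint probability at most $d(x,y)/(iR)$. Summing over $i$ and using $s\le re^L$, we get a contribution of at most
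\[
re^L(1+\ln2N)\,\frac{d(x,y)}R=\frac{d(x,y)}L.\qedhere
\]
\end{proof}

We now combine many scales, so that every point is served.

\begin{lemma}\label{lem:partition}
Let $(X,d)$ be a metric space with at most $n$ points, and let $0<\eps<1$ and $\delta>0$. There is a number $\tau\ge\delta\, n^{-C\eta/\eps}$, and there are random sets $A_x\subseteq X$ and random numbers $s_x\in[\tau,\delta]$ for $x\in X$, such that $|A_x|\le N$, $d(x,A_x)\le s_x$, and for all $x,y\in X$,
\[
\E\big[\max\{s_x,s_y\}\cdot\one\{A_x\ne A_y\}\big]\le\eps\, d(x,y).
\]
\end{lemma}

\begin{proof}
Put
\[
J=\lceil\log n/\log N\rceil,\qquad m_2=\lceil\log 2J\rceil,\qquad m_1=\lceil\log m_2\rceil,\qquad L=2(m_1+2)/\eps,
\]
and let $\Theta$ be as in Lemma~\ref{lem:level}. Define $R_1=\delta$, $r_j=R_j/\Theta$ and $R_{j+1}=r_j/14$. For each \emph{level} $j=1,\dots,6J$ apply Lemma~\ref{lem:level} with $r=r_j$, independently. This gives a number $s^{(j)}\in[r_j,R_j]$ and a set $U_j$. Note that $s^{(1)}>s^{(2)}>\cdots$.

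If $x$ is not good at level $j$, then $|B(x,7R_j)|>N|B(x,7R_{j+1})|$. The sizes of these balls are non-increasing in $j$ and lie between $1$ and $n$. Hence every point fails to be good at fewer than $J$ levels.

Divide the levels into three consecutive blocks of $2J$ levels each. Independently of the choices above, \emph{select} $m_1$ independent uniform levels from the first block, $m_2$ independent uniform levels from the second block, and all levels of the third block. Let $\kappa(x)$ be the number of selected levels up to and including the first selected level at which $x$ is good. Such a level exists in the third block. In each block $x$ is good at more than half of the levels, so
\begin{equation}\label{eq:kappa}
\E\,\kappa(x)\le m_1+2^{-m_1}m_2+2^{-m_2}\cdot 2J\le m_1+2.
\end{equation}
Each point $x$ takes its set $A_x$, and its number $s_x=s^{(j)}$, from the first selected level $j$ with $x\in U_j$.

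Suppose that $A_x\ne A_y$, and let $j$ be the first selected level for which $U_j$ meets $\{x,y\}$. Then $x,y$ are split at level $j$, and $\max\{s_x,s_y\}=s^{(j)}$. Moreover, $j$ is among the first $\kappa(x)$ selected levels, and this list of levels is determined by the selection alone. Conditioning on the selection, Lemma~\ref{lem:level} and \eqref{eq:kappa} give
\[
\E\big[\max\{s_x,s_y\}\cdot\one\{A_x\ne A_y\}\big]\le\E\,\kappa(x)\cdot\frac{2d(x,y)}L\le\eps\,d(x,y).
\]
Finally take $\tau=r_{6J}\ge\delta(14\Theta)^{-6J}$. We have $J=O(\log n/\log\log n)$ and $\log\Theta=O(L+\log\log N)=O(\eps^{-1}\log\log\log n)$, which gives the bound on $\tau$.
\end{proof}

\subsection{Smoothing the cuts}

Let $(\Omega,\mu)$ be a finite probability space. We show that a set of indicator functions on $\Omega$ can be moved slightly so that its differences become bounded in $L_\infty$.

\begin{lemma}\label{lem:smooth}
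Let $X$ be a set of at most $n$ functions $\Omega\to\{0,1\}$, and let $0<\eps,\delta<1$. There are a map $F:X\to L_1(\mu)$ and a number $1\le K\le\delta^{-1}n^{C\eta/\eps}$ such that for all $x,y\in X$,
\[
\norm{F(x)-x}_1\le3\delta,\qquad
\norm{F(x)-F(y)}_1\le(1+6\eps)\norm{x-y}_1,\qquad
\norm{F(x)-F(y)}_\infty\le K\norm{x-y}_1.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:partition} to $X$ with the metric of $L_1(\mu)$. A set $A\subseteq X$ with $|A|\le N$ divides $\Omega$ into at most $2^N$ atoms, according to the values of its members. Call an atom \emph{light} if its measure is less than $\tau2^{-N}$. The light atoms have total measure at most $\tau$. For a function $g$ on $\Omega$, let $P_Ag$ be zero on the light atoms, and on every other atom let it be the average of $g$ over that atom. The operator $P_A$ is linear, it maps $[0,1]$-valued functions to $[0,1]$-valued functions, and
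\begin{equation}\label{eq:PA}
\norm{P_Ag}_1\le\norm g_1,\qquad\norm{P_Ag}_\infty\le\frac{2^N}\tau\norm g_1,\qquad\norm{P_Aa-a}_1\le\tau\quad(a\in A).
\end{equation}
Comparing $x$ with the nearest member of $A_x$, we get
\begin{equation}\label{eq:approx}
\norm{P_{A_x}x-x}_1\le2s_x+\tau\le3s_x.
\end{equation}
Define $F(x)=\E\,P_{A_x}x$. The first inequality of the lemma follows from \eqref{eq:approx}.

Fix $x,y$, and let $g=P_{A_x}x-P_{A_y}y$, so that $F(x)-F(y)=\E g$. If $A_x=A_y$, then \eqref{eq:PA} gives
\[
\norm g_1\le\norm{x-y}_1\qquad\text{and}\qquad\norm g_\infty\le\frac{2^N}\tau\norm{x-y}_1.
\]
If $A_x\ne A_y$, then by \eqref{eq:approx} and because $s_x\ge\tau$,
\[
\norm g_1\le\norm{x-y}_1+6\max\{s_x,s_y\}\qquad\text{and}\qquad\norm g_\infty\le1\le\frac{\max\{s_x,s_y\}}\tau.
\]
Taking expectations and using Lemma~\ref{lem:partition} gives the other two inequalities, with $K=(2^N+1)/\tau$. The bound on $K$ holds because $2^N=n^{O(\eta)}$.
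\end{proof}

\subsection{Deducing the upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Like every finite $L_1$ metric, the metric of $X$ has a cut representation
\[
d_{xy}=\sum_{S\subseteq X}c_S\,|\one_S(x)-\one_S(y)|,\qquad c_S\ge0.
\]
Take each $S$ an independent Poisson number of times with mean $\eps c_S$, and let $\omega\subseteq X$ be the symmetric difference of all the sets taken. Let $\mu$ be the law of $\omega$, and associate with $x$ the function $\bar x(\omega)=\one\{x\in\omega\}$. We have $\bar x(\omega)\ne\bar y(\omega)$ exactly when a Poisson variable of mean $\eps d_{xy}$ is odd. Since $d_{xy}\le1$,
\begin{equation}\label{eq:poisson}
\bar d_{xy}:=\norm{\bar x-\bar y}_1=\tfrac12\big(1-e^{-2\eps d_{xy}}\big)\in\big[(1-\eps)\eps d_{xy},\ \eps d_{xy}\big].
\end{equation}

Apply Lemma~\ref{lem:smooth} to the functions $\bar x$, with $\eps\delta/6$ in place of $\delta$, and write $F(x)$ for the image of $\bar x$. Sample $\omega_1,\dots,\omega_k$ independently from $\mu$, where $k=\lceil30K\eps^{-2}\ln n\rceil$, and put
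\[
g(x)=\frac1k\big(F(x)(\omega_1),\dots,F(x)(\omega_k)\big)\in\ell_1^k.
\]
For $x\ne y$, the ratio $\norm{g(x)-g(y)}_1/\bar d_{xy}$ is an average of $k$ independent variables. They take values in $[0,K]$ and have mean $\norm{F(x)-F(y)}_1/\bar d_{xy}\le7$, so their variance is at most $7K$. By Bernstein's inequality, the average deviates from its mean by more than $\eps$ with probability at most $2\exp(-k\eps^2/(15K))\le2/n^2$. Hence there is a sample for which all pairs satisfy
\[
(1-\eps)\bar d_{xy}-\eps\delta\le\norm{g(x)-g(y)}_1\le(1+7\eps)\bar d_{xy}.
\]
By \eqref{eq:poisson}, the map $f=g/(\eps(1+7\eps))$ is non-expansive and satisfies $\hat d_{xy}\ge(1-9\eps)d_{xy}-\delta$. The factors $\ln n$ and $\eps^{-O(1)}$ in $k$ are at most $n^{O(\eta/\eps)}$. Replacing $\eps$ by $\eps/9$ completes the proof.
\end{proof}

\section{Lower bound for average distortion}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Fix integers $k,N\ge2$. From now on $N$ is a free parameter, which we choose at the end. Put
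\[
p=2\lceil\log k\rceil,\qquad h=p\lceil\log N\rceil,\qquad K=6N^2(h+1),\qquad M=K^2,\qquad W=100MN.
\]

Let $\Omega$ be the set of polynomials of degree less than $p$ over the field with $2^{\lceil\log N\rceil}$ elements. It has $2^h$ members, and we give it the uniform probability measure $\mu$. Evaluating $\omega\in\Omega$ at $N$ fixed distinct points, and reading one bit of each value, gives a vector $r(\omega)\in\{-1,1\}^N$ whose coordinates are $p$-wise independent uniform signs. For every Euclidean unit vector $\theta$, Khintchine's inequality then gives $\E_\omega\inp\theta{r(\omega)}^p\le p^{p/2}$. So for any unit vectors $\theta_1,\dots,\theta_k$,
\begin{equation}\label{eq:max}
\E_\omega\max_{j\le k}|\inp{\theta_j}{r(\omega)}|\le k^{1/p}\sqrt p\le\sqrt{2p}.
\end{equation}

Identify $\Omega$ with the leaves of a complete binary tree of height $h$, and identify each node with the set $I$ of leaves below it. Put $\sigma_I=K^{-\mathrm{depth}(I)}$, where the root $\Omega$ has depth $0$. For $z\in\R^N$ define $z_I\in L_1(\mu)$ by
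\[
z_I(\omega)=\inp z{r(\omega)}\,\one_I(\omega).
\]
Then $\norm{z_I}\le N\norm z_\infty\,\mu(I)$, and $\norm{(e_i)_I}=\mu(I)$ for each standard basis vector $e_i$.

For a leaf $\omega$, let $\mathcal B(\omega)$ consist of the root and of both children of every proper ancestor of $\omega$. Let $G$ be the set of all sums
\[
\sum_{I\in\mathcal B(\omega)}\sigma_I\,(z^I)_I,\qquad\omega\in\Omega,\quad z^I\in\{-2M,\dots,2M\}^N.
\]
Summing over the depths shows that $\norm g\le4MN$ for all $g\in G$. Our set is
\[
X=\big\{w_\Omega+g:\ w\in\{0,\dots,W-1\}^N,\ g\in G\big\}\subset L_1(\mu).
\]
For now we regard $X$ as a multiset indexed by the pairs $(w,g)$. Its size satisfies
\begin{equation}\label{eq:size}
\log|X|\le\log\big(W^N\,2^h\,(4M+1)^{N(2h+1)}\big)=O\big(Nh\log(Nh)\big).
\end{equation}

\subsection{Extracting a linear map}

Let $f:X\to\ell_1^k$ be non-expansive. Below, $z,z',z^0,z^1$ denote independent uniform elements of $\{0,\dots,M-1\}^N$. We use the following fact repeatedly. Shifting such a vector by an integer vector $v$ changes its law by at most $\norm v_1/M$ in total variation. It therefore changes the expectation of a function of norm at most $a$ by at most $2a\norm v_1/M$.

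A \emph{base point} for a node $I$ is a point $b=w_\Omega+\sum_{I'}\sigma_{I'}(z^{I'})_{I'}$. Here $w\in\{0,\dots,W-1\}^N$, each $z^{I'}$ is in $\{0,\dots,M-1\}^N$, and $I'$ ranges over the proper ancestors of $I$, their siblings, and the sibling of $I$. For such a point define the averaged difference quotient
\[
\Delta_i(b,I)=\frac1{\sigma_I}\,\E_z\Big[f\big(b+\sigma_I(z+e_i)_I\big)-f\big(b+\sigma_Iz_I\big)\Big].
\]
The next lemma says that these quotients are close to the images of the vectors $(e_i)_I$ under one linear contraction. In its proof all coefficient vectors stay in $\{-1,\dots,M+K\}^N$, and they involve only the nodes of a single set $\mathcal B(\omega)$. So $f$ is evaluated only at points of $X$.

\begin{lemma}\label{lem:linear}
Let $I$ be a node of height $\ell$, and let $b$ be a base point for $I$. There are vectors $u_\omega\in\ell_1^k$ for $\omega\in I$, with $\norm{u_\omega}\le2^{-h}$, such that for every $i\le N$,
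\[
\Big\|\Delta_i(b,I)-\sum_{\omega\in I}r_i(\omega)u_\omega\Big\|\le\frac{4N(\ell+1)}K\,\mu(I).
\]
\end{lemma}

\begin{proof}
We use induction on $\ell$, and write $\sigma=\sigma_I$.

Suppose first that $I=\{\omega\}$ is a leaf. Put $S=\inp z{r(\omega)}$ and
\[
\psi(s)=\sigma^{-1}\big[f(b+\sigma(s+1)\one_I)-f(b+\sigma s\one_I)\big],
\]
so that $\norm{\psi(s)}\le2^{-h}$. Let $u_\omega=\E\psi(S)$. If $r_i(\omega)=1$, then $\Delta_i(b,I)=u_\omega$. If $r_i(\omega)=-1$, then $\Delta_i(b,I)=-\E\psi(S-1)$. Replacing $S$ by $S-1$ amounts to shifting one coordinate of $z$ by one, so this is within $2\mu(I)/M$ of $-u_\omega$.

Now let $I$ have children $I_0,I_1$, and write $\sigma'=\sigma/K$. We claim that
\begin{equation}\label{eq:recurrence}
\Big\|\Delta_i(b,I)-\E_{z,z'}\Big[\Delta_i\big(b+\sigma z_I+\sigma'z'_{I_1},\,I_0\big)+\Delta_i\big(b+\sigma z_I+\sigma'z'_{I_0},\,I_1\big)\Big]\Big\|\le\frac{4N}K\,\mu(I).
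\end{equation}
The points in \eqref{eq:recurrence} are base points for $I_0$ and $I_1$, and their laws do not depend on $i$. Thus the lemma follows from \eqref{eq:recurrence}, by averaging over $z,z'$ the vectors $u_\omega$ given by the induction hypothesis.

To prove \eqref{eq:recurrence}, let
\[
\bar f(y)=\E_{z^0,z^1}\,f\big(y+\sigma'z^0_{I_0}+\sigma'z^1_{I_1}\big).
\]
Then $\norm{\bar f(y)-f(y)}\le\sigma'MN\mu(I)$. In the definition of $\Delta_i(b,I)$ the sum over the $i$th coordinate of $z$ telescopes. So $\Delta_i(b,I)$ is $1/(\sigma M)$ times an average of differences of two values of $f$, one taken at $z_i=M$ and the other at $z_i=0$. Replacing $f$ by $\bar f$ in that definition therefore causes an error of at most
\[
\frac{2\sigma'MN\mu(I)}{\sigma M}=\frac{2N}K\,\mu(I).
\]

Next fix $y=b+\sigma z_I$. Go from $y$ to $y+\sigma(e_i)_I$ by $K$ steps equal to $\sigma'(e_i)_{I_0}$, followed by $K$ steps equal to $\sigma'(e_i)_{I_1}$. This writes $\sigma^{-1}[\bar f(y+\sigma(e_i)_I)-\bar f(y)]$ as the sum of two averages, each of $K$ terms. A term of the first average is
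\[
\frac1{\sigma'}\,\E_{z^0,z^1}\Big[f\big(y+\sigma'(z^0+e_i)_{I_0}+\sigma'z^1_{I_1}\big)-f\big(y+\sigma'z^0_{I_0}+\sigma'z^1_{I_1}\big)\Big]=\E_{z'}\,\Delta_i\big(y+\sigma'z'_{I_1},I_0\big),
\]
except that $(z^0,z^1)$ is shifted. The terms of the second average are of the same form, with $I_0$ and $I_1$ interchanged. Every shift has $\ell_1$ norm at most $2K$, and the quotients being averaged have norm at most $\mu(I)/2$. Removing the shifts thus changes each of the two averages by at most $2K\mu(I)/M=2\mu(I)/K$. The total error is at most $(2N+4)\mu(I)/K\le4N\mu(I)/K$, which proves \eqref{eq:recurrence}.
\end{proof}

\subsection{Bounding the average distances}

\begin{lemma}\label{lem:averages}
Let $x,x'$ be independent uniform members of the multiset $X$, and let $f:X\to\ell_1^k$ be non-expansive. Then
\[
\E\norm{x-x'}\ge\frac{W\sqrt N}{12}\qquad\text{and}\qquad\big(\E\norm{f(x)-f(x')}^2\big)^{1/2}\le3W\sqrt p.
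\]
\end{lemma}

\begin{proof}
Write $x=w_\Omega+g$ and $x'=w'_\Omega+g'$. The coordinates of $w-w'$ are independent and symmetric, and $\E|w_i-w_i'|\ge W/4$. For each $\omega$, Khintchine's inequality gives
\[
\E|\inp{w-w'}{r(\omega)}|\ge\frac{\E\norm{w-w'}_2}{\sqrt2}\ge\frac{\E\norm{w-w'}_1}{\sqrt{2N}}\ge\frac{W\sqrt N}6.
\]
Since $\norm{g-g'}\le8MN=0.08W$, the first inequality follows.

For the second inequality, put $\phi(w)=\E_zf((w+z)_\Omega)$ for $w\in\{0,\dots,W\}^N$. Extend $\phi$ to $[0,W]^N$ by multilinear interpolation on each unit cell. Let $y$ be an interior point of the cell with lowest corner $w$. The derivative $\partial_i\phi(y)$ is a convex combination of the differences $\phi(w+a+e_i)-\phi(w+a)$, where $a\in\{0,1\}^N$ and $a_i=0$. Each difference is within $2N/M$ of $\Delta_i(w_\Omega,\Omega)$, because it is obtained by shifting $z$ by $a$. By Lemma~\ref{lem:linear} there are vectors $u_\omega$ of norm at most $2^{-h}$ such that for all $i$,
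\begin{equation}\label{eq:gradient}
\Big\|\partial_i\phi(y)-\sum_{\omega\in\Omega}r_i(\omega)u_\omega\Big\|\le\frac{4N(h+1)}K+\frac{2N}M\le\frac1N.
\end{equation}
For $j\le k$ let $a_j=\sum_\omega u_\omega(j)\,r(\omega)\in\R^N$, and let $\theta_j$ be a unit vector with $\inp{\theta_j}{a_j}=\norm{a_j}_2$. By \eqref{eq:max},
\[
\sum_{j\le k}\norm{a_j}_2=\sum_\omega\sum_{j\le k}u_\omega(j)\inp{\theta_j}{r(\omega)}\le\E_\omega\max_{j\le k}|\inp{\theta_j}{r(\omega)}|\le\sqrt{2p}.
\]
Let $v$ be uniform in $[-1,1]^N$. By \eqref{eq:gradient}, the derivative of $\phi$ at $y$ in the direction $v$ has norm at most $1+\sum_j|\inp v{a_j}|$. Minkowski's inequality now gives
\begin{equation}\label{eq:derivative}
\big(\E_v\norm{\partial_v\phi(y)}^2\big)^{1/2}\le1+\sqrt{2p}.
\end{equation}

We pass from derivatives to distances by following a billiard path in the cube. Let $\xi$ be uniform in the torus $(\R/2W\mathbb Z)^N$ and independent of $v$. Let $\pi$ fold the torus onto $[0,W]^N$, by taking the distance to $0$ in each coordinate, and put $y_t=\pi(\xi+tv)$. The points $\xi$ and $\xi+Wv$ are independent and uniform, so $y_0$ and $y_W$ are independent and uniform in $[0,W]^N$. For each fixed $t$, the point $\xi+tv$ is uniform and independent of $v$. The velocity of the path at time $t$ is $v$ with sign changes determined by this point. Hence the velocity is uniform in $[-1,1]^N$ and independent of $y_t$. Integrating \eqref{eq:derivative} over $0\le t\le W$ gives
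\[
\big(\E\norm{\phi(y_0)-\phi(y_W)}^2\big)^{1/2}\le W(1+\sqrt{2p}).
\]
Finally, we may take $w$ and $w'$ to be the coordinatewise integer parts of $y_0$ and $y_W$. The vector $\phi(y_0)$ is an average of values of $f$ at points within $MN$ of $w_\Omega$, so $\norm{\phi(y_0)-f(x)}\le5MN$. Likewise $\norm{\phi(y_W)-f(x')}\le5MN$. The second inequality follows, since $W(1+\sqrt{2p})+10MN\le3W\sqrt p$.
\end{proof}

\subsection{Deducing the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Average distortion is always at least $1$, so we may assume that $\log k\le\sqrt{\log n}$. For a small absolute constant $c_0$, take
\[
N=\Big\lfloor\frac{c_0\log n}{\log k\,(\log\log n)^2}\Big\rfloor.
\]
Then $N\ge2$ for large $n$. Also $h=O(\log k\log\log n)$ and $\log(Nh)=O(\log\log n)$, so \eqref{eq:size} gives $|X|\le n$.

To obtain exactly $n$ points, repeat each member of $X$ either $\lfloor n/|X|\rfloor$ or $\lceil n/|X|\rceil$ times. This changes the probability of each member by a factor between $1/2$ and $2$. Then make the points distinct, by keeping one copy of each point in place and moving the other copies by less than $1$. A non-expansive map on the resulting set restricts to a non-expansive map on $X$. Hence both bounds of Lemma~\ref{lem:averages} hold for the new set, up to absolute constant factors. For $1\le q\le2$, the $q$-average distortion is therefore at least
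\[
\frac{\E\norm{x-x'}}{(\E\norm{f(x)-f(x')}^2)^{1/2}}=\Omega\bigg(\sqrt{\frac Np}\bigg)=\Omega\bigg(\frac{\sqrt{\log n}}{\log k\cdot\log\log n}\bigg).
\]
The space $L_1(\mu)$ is isometric to a subspace of $\ell_1$, so the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABN11} I.~Abraham, Y.~Bartal, and O.~Neiman. Advances in metric embedding theory. \emph{Advances in Mathematics}, 228(6):3026--3126, 2011.

\bibitem{AK17} N.~Alon and B.~Klartag. Optimal compression of approximate inner products and dimension reduction. In \emph{FOCS}, 2017.

\bibitem{ACNN11} A.~Andoni, M.~Charikar, O.~Neiman, and H.~L. Nguyen. Near linear lower bound for dimension reduction in $\ell_1$. In \emph{FOCS}, 2011.

\bibitem{ARV09} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 56(2), 2009.

\bibitem{Ass83} P.~Assouad. Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France}, 111(4):429--448, 1983.

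\bibitem{BFN19} Y.~Bartal, N.~Fandina, and O.~Neiman. Dimensionality reduction: theoretical perspective on practical measures. In \emph{NeurIPS}, 2019.

\bibitem{BFL21} Y.~Bartal, O.~N. Fandina, and K.~G. Larsen. Optimality of the Johnson-Lindenstrauss dimensionality reduction for practical measures. arXiv:2107.06626, 2021.

\bibitem{BG16} Y.~Bartal and L.-A. Gottlieb. Dimension reduction techniques for $\ell_p$ ($1<p<2$), with applications. In \emph{SoCG}, 2016.

\bibitem{Bou87} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In \emph{Geometrical Aspects of Functional Analysis}, Lecture Notes in Math. 1267, 1987.

\bibitem{BC05} B.~Brinkman and M.~Charikar. On the impossibility of dimension reduction in $\ell_1$. \emph{J. ACM}, 52(5):766--788, 2005.

\bibitem{CKR04} G.~Calinescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34(2):358--372, 2004.

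\bibitem{CS02} M.~Charikar and A.~Sahai. Dimension reduction in the $\ell_1$ norm. In \emph{FOCS}, 2002.

\bibitem{Esk22} A.~Eskenazis. Average distortion embeddings, nonlinear spectral gaps, and a metric John theorem (after Assaf Naor). S\'eminaire Bourbaki, arXiv:2201.12620, 2022.

\bibitem{FJS88} T.~Figiel, W.~B. Johnson, and G.~Schechtman. Factorizations of natural embeddings of $l_p^n$ into $L_r$, I. \emph{Studia Math.}, 89(1):79--103, 1988.

\bibitem{Jain26} V.~Jain. The sharp dimension bound in the Johnson--Lindenstrauss lemma. arXiv:2608.13782, 2026.

\bibitem{JL} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemporary Mathematics}, 26:189--206, 1984.

\bibitem{KSW09} J.~Kleinberg, A.~Slivkins, and T.~Wexler. Triangulation and embedding using small sets of beacons. \emph{J. ACM}, 56(6), 2009.

\bibitem{KLMN05} R.~Krauthgamer, J.~R. Lee, M.~Mendel, and A.~Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.}, 15(4):839--858, 2005.

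\bibitem{KNT21} D.~Kush, A.~Nikolov, and H.~Tang. Near neighbor search via efficient average distortion embeddings. In \emph{SoCG}, 2021.

\bibitem{KOR00} E.~Kushilevitz, R.~Ostrovsky, and Y.~Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. \emph{SIAM J. Comput.}, 30(2):457--474, 2000.

\bibitem{LN17} K.~G. Larsen and J.~Nelson. Optimality of the Johnson-Lindenstrauss lemma. In \emph{FOCS}, 2017.

\bibitem{LMN05} J.~R. Lee, M.~Mendel, and A.~Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. \emph{European J. Combin.}, 26(8):1180--1190, 2005.

\bibitem{LN04} J.~R. Lee and A.~Naor. Embedding the diamond graph in $L_p$ and dimension reduction in $L_1$. \emph{Geom. Funct. Anal.}, 14(4):745--747, 2004.

\bibitem{LN05} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160(1):59--95, 2005.

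\bibitem{Lin64} J.~Lindenstrauss. On nonlinear projections in Banach spaces. \emph{Michigan Math. J.}, 11:263--287, 1964.

\bibitem{Naor18} A.~Naor. Metric dimension reduction: a snapshot of the Ribe program. In \emph{Proceedings of the ICM}, 2018. arXiv:1809.02376.

\bibitem{Naor21} A.~Naor. An average John theorem. \emph{Geometry and Topology}, 25(4):1631--1717, 2021.

\bibitem{NR13} I.~Newman and Y.~Rabinovich. On multiplicative $\lambda$-approximations and some geometric applications. \emph{SIAM J. Comput.}, 42(3):855--883, 2013.

\bibitem{OAI26} OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint, \url{github.com/openai/math}, September 2026.

\bibitem{PR75} A.~Pe{\l}czy\'nski and H.~P. Rosenthal. Localization techniques in $L^p$ spaces. \emph{Studia Math.}, 52:263--289, 1975.

\bibitem{Pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, 1986.

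\bibitem{Rab08} Y.~Rabinovich. On average distortion of embedding metrics into the line. \emph{Discrete Comput. Geom.}, 39(4):720--733, 2008.

\bibitem{Tal90} M.~Talagrand. Embedding subspaces of $L_1$ into $\ell_1^N$. \emph{Proc. Amer. Math. Soc.}, 108(2):363--369, 1990.

\end{thebibliography}

\appendix

\section{Metric spaces of an arbitrary diameter}\label{app:diameter}

Here we prove Theorem~\ref{thm:terminal}. We write each point as a sum of bounded pieces, one for each range of scales, and apply Proposition~\ref{prop:bounded} to the pieces. We call the points of $T$ \emph{terminals}. Put $\Gamma=e^{1/\eps}$ and $\Lambda=32\Gamma/\eps$.

Call a scale $s>0$ \emph{free} if no distance between two terminals lies in $[s/\Lambda,s\Lambda]$. On a logarithmic axis, the scales that are not free have total length at most $(t^2-t)\ln\Lambda$. So for each $j\in\mathbb Z$ we can choose a free scale $s_j\in[\Lambda^{j(t^2+1)},\Lambda^{j(t^2+1)+t^2}]$. These scales satisfy
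\[
\Lambda\le s_{j+1}/s_j\le\Lambda^{2t^2+1}.
\]
Since $s_j$ is free, being at distance less than $s_j/\Lambda$ is an equivalence relation on $T$. Fix an order on $T$, and let $T_j$ consist of the first terminal of each class. Distinct points of $T_j$ are more than $\Lambda s_j$ apart.

Let $\lambda(u)$ equal $1$ for $u\le1$, $1-\eps\ln u$ for $1\le u\le\Gamma$, and $0$ for $u\ge\Gamma$. For $x\in L_1$ define
\[
Q_j(x)=\sum_{a\in T_j}\lambda\big(\norm{x-a}/s_j\big)\,(x-a),\qquad H_j(x)=Q_{j+1}(x)-Q_j(x).
\]
At most one term of the sum is nonzero, so $\norm{Q_j(x)}\le\Gamma s_j$ and $\norm{H_j(x)}\le2\Gamma s_{j+1}$. On $X$, the map $Q_j$ vanishes when $j$ is sufficiently negative, and it equals $x-a_0$ when $j$ is sufficiently large, where $a_0$ is the first terminal. Hence only finitely many $H_j$ are nonzero on $X$, and
\begin{equation}\label{eq:telescope}
x-y=\sum_j\big(H_j(x)-H_j(y)\big)\qquad(x,y\in X).
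\end{equation}

\begin{lemma}\label{lem:pieces}
For all $x,y\in X$ we have $\sum_j\norm{H_j(x)-H_j(y)}\le(1+2\eps)\norm{x-y}$.
\end{lemma}

\begin{proof}
For $v\in L_1$ put $\lambda_j(v)=\sum_{a\in T_j}\lambda(\norm{v-a}/s_j)\in[0,1]$. Say that $v$ is \emph{in transition} at $j$ if $s_j\le\norm{v-a}\le\Gamma s_j$ for some $a\in T_j$. Suppose that $\norm{v-a}\le\Gamma s_j$ for some $a\in T_j$, and let $j'>j$. Then $v$ is within $\Gamma s_j+s_{j'}/\Lambda<s_{j'}$ of a point of $T_{j'}$. So $\lambda_{j'}(v)=1$, and $v$ is not in transition at $j'$. It follows that $\lambda_j(v)$ is non-decreasing in $j$, and that $v$ is in transition at no more than one index.

Let $v$ move along the segment from $y$ to $x$ with velocity $w=x-y$. At almost every time, the derivative of $Q_j(v)$ is $\lambda_j(v)w$ plus an error. The error vanishes unless $v$ is in transition at $j$, and its norm is at most $\eps\norm w$ because $|u\lambda'(u)|\le\eps$. The derivatives of the maps $H_j$ therefore have norms summing to at most
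\[
\sum_j\big(\lambda_{j+1}(v)-\lambda_j(v)\big)\norm w+2\eps\norm w\le(1+2\eps)\norm w.
\]
Integrating along the segment proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:terminal}]
The set $H_j(X)$ has at most $n$ points and diameter at most $4\Gamma s_{j+1}$. Rescale it and apply Proposition~\ref{prop:bounded} with $\delta=\Lambda^{-2t^2-2}$. We obtain non-expansive maps $f_j:H_j(X)\to\ell_1^k$, with a common $k\le e^{O(t^2/\eps)}n^{C\eta/\eps}$, such that
\[
\norm{f_j(u)-f_j(v)}\ge(1-\eps)\norm{u-v}-\eps s_j\qquad(u,v\in H_j(X)).
\]
Take $f_j=0$ when $H_j$ vanishes on $X$, and define
\[
f(x)=\Big(\sum_{j\text{ even}}f_j(H_j(x)),\ \sum_{j\text{ odd}}f_j(H_j(x))\Big)\in\ell_1^{2k}.
\]
By Lemma~\ref{lem:pieces}, $\norm{f(x)-f(y)}\le(1+2\eps)d_{xy}$.

For the lower bound fix $x\ne y$, and put $m=\max\{d_{xy},d(x,T)\}$. Let $i$ be the least index with $s_i\ge4m$. Both $x$ and $y$ are within $2m$ of one terminal. So for $j\ge i$ they are both within $s_j$ of one point of $T_j$, and $Q_j(x)-Q_j(y)=x-y$. Hence $H_j(x)=H_j(y)$ for all $j\ge i$. At the other end, since $s_{i-1}<4m$,
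\[
\sum_{j\le i-3}\norm{H_j(x)-H_j(y)}\le4\Gamma\sum_{j\le i-2}s_j\le\frac{8\Gamma s_{i-1}}\Lambda\le\eps m.
\]
By \eqref{eq:telescope}, the two remaining indices $j=i-2$ and $j=i-1$ contribute at least $d_{xy}-\eps m$ to $\sum_j\norm{H_j(x)-H_j(y)}$. These two indices have different parity, and both have $s_j<4m$. Therefore
\[
\norm{f(x)-f(y)}\ge(1-\eps)(d_{xy}-\eps m)-8\eps m-\eps m\ge d_{xy}-11\eps m.
\]
The map $f/(1+2\eps)$ is non-expansive and shortens $d_{xy}$ by at most $13\eps m$. Replacing $\eps$ by $\eps/13$ proves the theorem.
\end{proof}

\section{From terminals to distortion measures}\label{app:measures}

In this appendix $x$ and $y$ are independent uniform points of $X$, and $\norm{\cdot}_q$ is the $L_q$ norm of a random variable.

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Choose $x_0\in X$ with $\E_y\,d(x_0,y)\le\E\,d_{xy}$. The triangle inequality gives $d(x,x_0)\le\E_y\,d_{xy}+\E\,d_{xy}$. Hence $\norm{d(x,x_0)}_q\le2\norm{d_{xy}}_q$ for every $q\ge1$. Apply Theorem~\ref{thm:terminal} with $T=\{x_0\}$ and with $\eps/6$ in place of $\eps$. The factor $e^{O(1/\eps)}$ in the dimension is at most $n^{O(\eta/\eps)}$. For every $q\ge1$ we get
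\[
\big\|d_{xy}-\hat d_{xy}\big\|_q\le\frac\eps6\big(\norm{d_{xy}}_q+\norm{d(x,x_0)}_q\big)\le\frac\eps2\norm{d_{xy}}_q.
\]
So $\Stress_q(f)\le\eps/2$, and the $q$-average distortion is at most $(1-\eps/2)^{-1}\le1+\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Let $T$ consist of $t=\lceil2/\gamma\rceil$ independent uniform points of $X$. Given $x$, the point $y$ and these $t$ points are exchangeable. So $\Pr[d_{xy}<d(x,T)]\le1/(t+1)\le\gamma/2$. Since $\Pr[x\ne y]\ge1/2$, there is a choice of $T$ for which $d(x,T)\le d_{xy}$ for all but a $\gamma$ fraction of the pairs of distinct points. For these pairs Theorem~\ref{thm:terminal} gives $\hat d_{xy}\ge(1-\eps)d_{xy}$. For the remaining pairs $|\hat d_{xy}/d_{xy}-1|\le1$, because $f$ is non-expansive. Hence $\Energy_q(f)\le(\eps^q+\gamma)^{1/q}\le\eps+\gamma^{1/q}$.
\end{proof}

\end{document}
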